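\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vol}{\operatorname{vol}}

\title{Failure of the Markov Property for Geodesics\\ in Uniform Lattices of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
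\maketitle

\begin{abstract}
By a theorem of Cannon and Gromov, a uniform lattice of real rank one has a regular geodesic normal form over every finite generating set. We show that this fails for every irreducible uniform lattice of rank at least two, already for the generating sets provided by the symmetric space. No regular geodesic normal form exists over the set of lattice elements that move a base point by at most $T$, for any sufficiently large $T$. The same holds for every generating set whose word metric is asymptotically close to a multiple of the Riemannian distance. In particular, an irreducible uniform lattice is strongly Markov if and only if its rank is one. The proof confronts local modifications of words with measure rigidity for the Weyl chamber flow.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the problem of generating shortest words in a lattice by a finite automaton. A \emph{geodesic normal form} for a group $\Gamma$ with a finite generating set $S$ is a set
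\[
L\subseteq S^{*}
\]
of words that contains, for each element, exactly one representative of minimal length. It is \emph{regular} if a finite automaton accepts it. In that case the word metric, a global object, is encoded in the local transitions of a finite graph. Cannon \cite{Can} found such an encoding for uniform lattices acting on hyperbolic space, and Gromov \cite{Gro} extended it to hyperbolic groups. A group that has a prefix-closed regular geodesic normal form over every finite generating set is called \emph{strongly Markov}; see \cite{GH,CM}. All uniform lattices of real rank one have this property.

We decide whether the property extends to higher rank. Let $\Gamma$ be an irreducible uniform lattice in a semisimple Lie group $G$ of real rank at least two, for example in $\mathrm{SL}_3(\R)$ or in $\mathrm{PSL}_2(\R)\times\mathrm{PSL}_2(\R)$. The symmetric space of $G$, with distance $d$ and base point $o$, supplies the generating sets
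\[
S_T:=\{\gamma\in\Gamma\setminus\{1\} : d(o,\gamma o)\le T\},\qquad T\gg 0 .
\]
They are examples of what we call \emph{round} generating sets (Definition \ref{def:round}).

In Section \ref{sec:flats} we study the word length along flats. Among the elements whose Cartan projection is close to $nv$, the typical length is $nN(v)$, for a convex function $N$. We show that a set of elements which are longer than this by $tn$ has at most
\begin{equation*}
\exp\big(n(2\rho(v)-ct)+o(n)\big)
\end{equation*}
members, where $e^{2\rho(v)n}$ is the volume growth and $c>0$ (Proposition \ref{prop:slow}). What matters is that the loss is \emph{linear} in $t$. We obtain it from the measure classification of Einsiedler and Lindenstrauss \cite{EL}, by an averaging argument of the kind that Johnson and Rudolph used on the circle \cite{JR}.

In Section \ref{sec:local} we suppose that a regular geodesic normal form is given, and modify its words locally. A loop $u$ of the automaton can be inserted into a word or deleted from it, and the result is again a normal form. We find a positive density of \emph{sites} in typical words at which this changes the Cartan projection by that of $u$, up to an error that does not depend on $u$.

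In Section \ref{sec:main} we count insertions against deletions. This is the mechanism behind Kesten's pattern theorem \cite{Kes} and the theorem of Lanford and Ruelle \cite{LR}. Together with the linear loss it forces an identity
\begin{equation*}
|u|=\psi(\lambda(u))
\end{equation*}
on a Zariski dense semigroup of loops, where $\lambda$ is the Jordan projection and $\psi$ is a linear form. The left hand side is an integer, and this contradicts a density theorem of Benoist \cite{Ben}. We arrive at our main result (Theorem \ref{th:main}): \emph{$\Gamma$ has no regular geodesic normal form over any round generating set.} The conclusion persists if each element is allowed subexponentially many representatives.

We compare this with earlier work. Flats alone are no obstruction: groups acting simply transitively on the vertices of a building of type $\tilde A_n$ do have regular geodesic normal forms \cite{CS}. There are negative results for particular generating sets of virtually abelian groups \cite{NS}, and for groups with arbitrarily deep dead ends, such as the Heisenberg group; see \cite{BB}. These rest on the pumping lemma and on explicit geodesics. We know of no earlier obstruction for uniform lattices of higher rank, and ours needs no explicit geodesic.

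Our result has two limits. It does not exclude that some generating set which is not round carries a regular geodesic normal form. It also does not decide whether the language of \emph{all} geodesics over a round generating set can be regular.

The appendix fixes the notation for semisimple groups and states the results that we quote.

\section{Word Length along Flats}
\label{sec:flats}

In this section we determine the length of typical lattice elements, and bound the number of those that are longer.

\subsection{Round Generating Sets}

Throughout, $G$ is a connected semisimple Lie group with trivial centre, without compact factors, and of real rank at least two. Further, $\Gamma\subseteq G$ is an irreducible uniform lattice, and $d$ is a $G$-invariant Riemannian distance on $G/K$, with base point $o=K$. We use the Cartan projection $\kappa\colon G\to\fa^+$ and the representation $\pi$ of Appendix \ref{app:groups}. They satisfy
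\[
d(o,go)=\|\kappa(g)\|\qquad\text{and}\qquad \log\|\pi(g)\|=\chi(\kappa(g)).
\]
We rescale $d$ so that the linear form $\chi$ has norm one. It then attains the value $1$ at a single point $v_0$ of the unit ball, and $v_0$ lies in the interior of $\fa^+$. Hence we can fix $0<\eta<\theta$ such that
\begin{equation}
\label{eq:theta}
\|\xi\|\le1\ \text{ and }\ \chi(\xi)\ge 1-2\eta
\quad\Longrightarrow\quad
\alpha(\xi)\ge\theta\ \text{ for all positive roots }\alpha .
\end{equation}
We put $\varepsilon:=\eta/16$. This number depends only on $G$ and $d$.

\begin{definition}
\label{def:round}
Let $S$ be a finite symmetric generating set of $\Gamma$, with word length $|\cdot|$, and let $R:=\max_{s\in S}d(o,so)$. We call $S$ \emph{round} if
\[
\limsup_{\gamma\to\infty}\ \frac{R\,|\gamma|}{d(o,\gamma o)}\le 1+\varepsilon .
\]
\end{definition}

The opposite inequality $\|\kappa(\gamma)\|\le R|\gamma|$ holds for every generating set.

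\begin{example}
\label{ex:balls}
Suppose every point of $G/K$ is within distance $\Delta$ of the orbit $\Gamma o$. Cut the geodesic from $o$ to $\gamma o$ into pieces of length at most $T-2\Delta$, and move the cutting points into the orbit. This writes $\gamma$ as a product of at most $d(o,\gamma o)/(T-2\Delta)+1$ elements of $S_T$. So, for large $T$, every symmetric set $S$ with $S_T\subseteq S\subseteq S_{(1+\varepsilon/2)T}$ is round.
\end{example}

\begin{definition}
A set $L$ of geodesic words over $S$ is \emph{admissible} if every $\gamma\in\Gamma$ is represented by at least one and at most $e^{o(|\gamma|)}$ words of $L$.
\end{definition}

Geodesic normal forms are admissible. From now on $S$ is round and $L$ is admissible. We apply $\kappa$, $\lambda$ and $\pi$ to words through the elements they represent, and write $|w|$ for the number of letters of a word $w$. Constants may depend on $\Gamma$, $S$ and $L$.

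\subsection{The Typical Length}

Let $Y:=\Gamma\backslash G$, with invariant probability measure $\mu_Y$. The group $A=\exp\fa$ acts on $Y$ from the right. Choose a relatively compact Borel set $\Omega\subseteq G$ that meets every coset $\Gamma g$ exactly once, and define $[g]\in\Gamma$ by $g\in[g]\Omega$. For $b\in A$ we put
\[
D_b(\Gamma g):=\big|[g]^{-1}[gb]\big| .
\]
We have $D_{bb'}(\omega)\le D_b(\omega)+D_{b'}(\omega b)$ for $\omega\in Y$. Since the orbit map is a quasi-isometry, there is a constant $C$ such that
\begin{equation}
\label{eq:qi}
\big|D_b(\Gamma g)-|\gamma^{-1}\gamma'|\big|\le C\big(1+d(go,\gamma o)+d(gbo,\gamma' o)\big)
\end{equation}
for all $\gamma,\gamma'\in\Gamma$. For $v\in\fa$ and a probability measure $\mu$ on $Y$ that is invariant under $a=\exp v$, subadditivity allows us to define
\[
\sigma_v(\mu):=\lim_{n\to\infty}\frac1n\int D_{a^n}\,d\mu=\inf_n\frac1n\int D_{a^n}\,d\mu .
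\]

\begin{lemma}
\label{lem:speed}
The function $\sigma_v$ is upper semicontinuous and bounded by a constant multiple of $\|v\|$. It commutes with integrals of measures, and does not change if $\mu$ is translated by an element of $A$.
\end{lemma}

\begin{proof}
By \eqref{eq:qi}, every point has a neighbourhood on which $D_{a^n}$ oscillates by at most a constant $C'$ that is independent of $n$. A partition of unity gives continuous functions $\tilde D_n$ with $|\tilde D_n-D_{a^n}|\le C'$. Then
\[
\sigma_v(\mu)=\inf_n\frac1n\Big(\int\tilde D_n\,d\mu+C'\Big),
\]
which is upper semicontinuous. The bound follows from \eqref{eq:qi}, and the statement on integrals from dominated convergence. Since $b\in A$ commutes with $a$, the inequality \eqref{eq:qi} also bounds $|D_{a^n}(\omega b)-D_{a^n}(\omega)|$ independently of $n$ and $\omega$.
\end{proof}

The \emph{typical length} is the function $N(v):=\sigma_v(\mu_Y)$ on $\fa$. It is subadditive and positively homogeneous, hence convex. Since $S$ is round,
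\begin{equation}
\label{eq:N}
\|v\|\le R\,N(v)\le(1+\varepsilon)\|v\| .
\end{equation}

\begin{lemma}
\label{lem:typical}
Let $v\in\fa^+$ be non-zero. There is a constant $c_0>0$ such that, for every $\delta>0$ and all large $n$, at least $c_0e^{2\rho(v)n}$ elements $\gamma\in\Gamma$ satisfy
\[
\|\kappa(\gamma)-nv\|\le\delta n\qquad\text{and}\qquad\big||\gamma|-nN(v)\big|\le\delta n .
\]
\end{lemma}

\begin{proof}
The element $a=\exp v$ acts ergodically on $(Y,\mu_Y)$ by Moore's theorem. For $g\in\Omega$ we have $\kappa([ga^n])=nv+O(1)$, and Kingman's theorem gives $|[ga^n]|/n\to N(v)$ almost everywhere. So $[ga^n]$ has both properties for at least half of all $g\in\Omega$, if $n$ is large. It remains to show that each value $\gamma$ is attained on a set of volume $O(e^{-2\rho(\kappa(\gamma))})$.

That set lies in $B\cap\gamma Ba^{-n}$, where $B\supseteq\Omega$ is compact and $K$-bi-invariant. Let $B_1:=\{g:\|\kappa(g)\|\le1\}$ and $B':=B_1B$. For every $g\in B_1\gamma K$ we have
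\[
\vol(B'\cap gB'a^{-n})\ge\vol(B\cap\gamma Ba^{-n}).
\]
The integral of the left hand side over all $g\in G$ is $\vol(B')^2$. The set $B_1\gamma K$ contains all $g$ with $\|\kappa(g)-\kappa(\gamma)\|\le1$, so its volume is at least a constant multiple of $e^{2\rho(\kappa(\gamma))}$.
\end{proof}

\subsection{Long Elements are Rare}

For $t\in\R$ we write $t_+:=\max(t,0)$ and $t_-:=\max(-t,0)$. The rank of $G$ enters through the following result.

\begin{proposition}
\label{prop:slow}
For every compact subset $Q$ of the interior of $\fa^+$ there is a constant $c>0$ with the following property. Let $v\in Q$ and $t\in\R$. For infinitely many $n$ let $E_n\subseteq\Gamma$ be a non-empty set such that, uniformly for $\gamma\in E_n$,
\[
\kappa(\gamma)=nv+o(n)\qquad\text{and}\qquad|\gamma|\ge n(N(v)+t).
\]
Then $\limsup\frac1n\log\#E_n\le2\rho(v)-c\,t_+$.
\end{proposition}

\begin{proof}
Let $a:=\exp v$, and let $H$ be the limit superior. We turn the sets $E_n$ into a measure of entropy at least $H$, make this measure $A$-invariant, and compare it with $\mu_Y$.

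Write $\gamma\in E_n$ as $k_\gamma\exp(\kappa(\gamma))k'_\gamma$ with $k_\gamma,k'_\gamma\in K$, and put $\omega_\gamma:=\Gamma k_\gamma$. Then $d(k_\gamma a^no,\gamma o)=o(n)$, so that \eqref{eq:qi} gives
\begin{equation}
\label{eq:long}
D_{a^n}(\omega_\gamma)\ge n(N(v)+t)-o(n).
\end{equation}
We equip $G$ with a left-invariant Riemannian metric. Suppose that $\omega_\gamma a^j$ and $\omega_{\gamma'}a^j$ are $r$-close in $Y$ for $0\le j\le n$. If $r$ is small enough, depending on $a$ and the injectivity radius, then by induction on $j$ a single $\beta\in\Gamma$ makes $\beta k_\gamma a^j$ and $k_{\gamma'}a^j$ $r$-close for all these $j$. The case $j=0$ confines $\beta$ to a fixed finite set. The case $j=n$ gives $d(\beta\gamma o,\gamma'o)=o(n)$. So for given $\gamma$ there are only $e^{o(n)}$ such $\gamma'$. Hence, among the points $\omega_\gamma$, there is an $(n,r)$-separated set with at least $e^{-o(n)}\#E_n$ elements.

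We average the Dirac measures along the orbit segments of length $n$ of this set, and take a weak limit $\mu$ along a subsequence that realizes $H$. It is $a$-invariant, and $h_\mu(a)\ge H$ by fact (E1) of Appendix \ref{app:entropy}. For fixed $j$, subadditivity gives
\[
D_{a^n}(\omega)\le\frac1j\sum_{i=0}^{n-1}D_{a^j}(\omega a^i)+O(j).
\]
With \eqref{eq:long} and the functions $\tilde D_j$ from the proof of Lemma \ref{lem:speed} we get $\int\tilde D_j\,d\mu+C'\ge j(N(v)+t)$ for all $j$. Thus $\sigma_v(\mu)\ge N(v)+t$.

Translates of $\mu$ by elements of $A$ have the same entropy and the same value of $\sigma_v$. We average them over larger and larger balls in $A$, and take a weak limit $\mu'$. This measure is $A$-invariant. By (E2), (E3) and Lemma \ref{lem:speed},
\[
h_{\mu'}(a)\ge H\qquad\text{and}\qquad\sigma_v(\mu')\ge N(v)+t .
\]
Let $p$ be the total weight of those $A$-ergodic components of $\mu'$ that differ from $\mu_Y$. Lemma \ref{lem:speed} gives $t\le C''p\|v\|$ for a constant $C''$. Corollary \ref{cor:gap} gives $H\le2\rho(v)-p\min_{\alpha>0}\alpha(v)$. The claim follows.
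\end{proof}

A convex function is differentiable almost everywhere. We can therefore fix, for the rest of the article, a unit vector $v$ in the interior of $\fa^+$ at which $N$ is differentiable, and which is so close to $v_0$ that
\begin{equation}
\label{eq:v}
\chi(v)>(1-2\varepsilon)(1+\varepsilon).
\end{equation}
We put
\[
h:=2\rho(v),\qquad\nu:=N(v),\qquad\psi:=dN_v .
\]
Note that $\psi(v)=\nu>0$. For $\xi\in\fa$, $t\in\R$ and $\delta>0$ we consider the sets of words
\[
\cW_n(\xi,t;\delta):=\big\{w\in L:\ \|\kappa(w)-n(v+\xi)\|\le\delta n,\ \big||w|-n(\nu+t)\big|\le\delta n\big\},
\]
and we abbreviate $\cW_n(\delta):=\cW_n(0,0;\delta)$.

\begin{corollary}
\label{cor:count}
There are constants $c>0$ and $C_1$ such that, as $(\xi,\delta)\to0$ and uniformly in $t$,
\[
\limsup_{n\to\infty}\frac1n\log\#\cW_n(\xi,t;\delta)\le h+2\rho(\xi)-c\,(t-\psi(\xi))_++C_1\delta+o(\|\xi\|+\delta).
\]
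\end{corollary}

\begin{proof}
Passing from words to elements loses a factor $e^{o(n)}$, because $L$ is admissible. Keeping only elements whose Cartan projections lie in one unit ball loses a polynomial factor. Along a subsequence we then have $\kappa(\gamma)=nv'+o(n)$, with $\|v'-v-\xi\|\le\delta$. For $Q$ a fixed neighbourhood of $v$, Proposition \ref{prop:slow} yields the bound
\[
2\rho(v')-c\,(\nu+t-\delta-N(v'))_+ .
\]
Now we insert $N(v')=\nu+\psi(v'-v)+o(\|v'-v\|)$.
\end{proof}

\section{Local Modifications of Words}
\label{sec:local}

So far we have not used an automaton. In this section we find the places at which its loops can be inserted and deleted in a controlled way.

\subsection{Straight Words}

\begin{definition}
Let $\beta>0$. A word is \emph{$\beta$-forward} if each of its prefixes $p$ satisfies
\[
\log\|\pi(p)\|\ge(1-\beta)R|p|,
\]
and it is \emph{$\beta$-backward} if each of its suffixes $p$ satisfies this inequality.
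\end{definition}

Suppose a non-empty word $w$ is $2\eta$-forward or $2\eta$-backward. Applying \eqref{eq:theta} to $\kappa(w)/(R|w|)$ we get
\begin{equation}
\label{eq:regular}
\alpha(\kappa(w))\ge\theta R|w|\quad\text{for all positive roots }\alpha .
\end{equation}
Hence the singular value decomposition has the form
\begin{equation}
\label{eq:svd}
\pi(w)z=\|\pi(w)\|\,\big(f_w(z)\,e_w+E_wz\big),\qquad\|E_w\|\le e^{-\theta R|w|}.
\end{equation}
Here $e_w$ is a unit vector, $f_w$ is a unit covector, and the image of $E_w$ is orthogonal to $e_w$. We measure distances between unit vectors, and between unit covectors, up to sign.

\begin{lemma}
\label{lem:converge}
There is a constant $C$ with the following property. If $w$ is $2\eta$-forward and $p$ is a non-empty prefix, then $e_w$ is within $Ce^{-\theta R|p|}$ of $e_p$. If $w$ is $2\eta$-backward and $p$ is a non-empty suffix, then $f_w$ is within $Ce^{-\theta R|p|}$ of $f_p$.
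\end{lemma}

\begin{proof}
Let $ps$ be a prefix with $s\in S$. Then $e_{ps}=\pi(p)\pi(s)z/\|\pi(ps)\|$ for a unit vector $z$. Both $\pi(s)$ and its inverse have norm at most $e^R$. By \eqref{eq:svd}, the component of $e_{ps}$ orthogonal to $e_p$ has norm at most $e^{2R}e^{-\theta R|p|}$. We sum these bounds over the prefixes. The second claim follows by transposition.
\end{proof}

The next lemma is a version of Pliss' lemma \cite{Pli}.

\begin{lemma}
\label{lem:pliss}
There are $\tau\in(0,1)$ and $m_0$ such that the following holds for all $m\ge m_0$. Every word $w$ with $|w|\ge8m$ and $\log\|\pi(w)\|\ge(1-2\varepsilon)R|w|$ has at least $|w|/2$ factorizations $w=w'w''$ in which
\begin{enumerate}[(i)]
\item $w'$ is $\eta$-backward, $w''$ is $\eta$-forward, and both have at least $m$ letters;
\item the last $m$ letters $x$ of $w'$ and the first $m$ letters $y$ of $w''$ satisfy $|f_x(e_y)|\ge\tau$.
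\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=s_1\cdots s_\ell$. Choose a unit vector $z_\ell$ with $\|\pi(w)z_\ell\|=\|\pi(w)\|$, and put $z_{j-1}:=\pi(s_j)z_j$. The numbers
\[
a_j:=R-\log\big(\|z_{j-1}\|/\|z_j\|\big)
\]
are non-negative, and their sum is at most $2\varepsilon R\ell$. We call $t\in\{0,\dots,\ell\}$ \emph{good} if the average of the $a_j$ is at most $\eta R$ over every interval of the form $(t,t+k]$ or $(t-k,t]$. By the one-sided maximal inequality, applied in both directions, at most $4\varepsilon\ell/\eta=\ell/4$ values of $t$ are not good. So there are at least $\ell/2$ good values with $m\le t\le\ell-m$. Cutting $w$ after such a $t$ gives (i).

For (ii) let $z:=z_t/\|z_t\|$, and let $p$ consist of the last $k\le m$ letters of $w'$. Then
\[
\|\pi(p)z\|\ge e^{(1-\eta)Rk}\ge e^{-\eta Rk}\|\pi(p)\| .
\]
By \eqref{eq:svd} and Lemma \ref{lem:converge},
\[
|f_x(z)|\ge e^{-\eta Rk}-(C+1)e^{-\theta Rk}.
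\]
As $\eta<\theta$, we can fix $k$ such that the right hand side is positive, and we call it $2\tau$. Similarly, $z_t=\pi(y)z_{t+m}$ has norm at least $e^{-\eta Rm}\|\pi(y)\|\,\|z_{t+m}\|$. So the component of $z$ orthogonal to $e_y$ is at most $e^{-(\theta-\eta)Rm}$. For large $m$ this gives (ii).
\end{proof}

\subsection{Sites}

From now on we assume that $L$ is accepted by a deterministic finite automaton. A \emph{loop} at a state $q$ is a word that leads from $q$ to $q$. We fix $m\ge m_0$ such that $(C+1)e^{-\theta Rm}\le\tau^2/100$, with $C$ from Lemma \ref{lem:converge}.

\begin{definition}
Let $q$ be a state, let $x$ and $y$ be words of length $m$, and let $u$ be a loop at $q$. A \emph{$u$-site of level $\beta$} in a word $w\in L$ is a factorization $w=w'uw''$ such that
\begin{enumerate}[(i)]
\item the automaton is in the state $q$ after reading $w'$;
\item $w'$ is $\beta$-backward and ends with $x$;
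\item $w''$ is $\beta$-forward and begins with $y$.
\end{enumerate}
Its \emph{position} is $|w'|$. If $u$ is the empty word, we speak of an \emph{empty site}.
\end{definition}

\begin{lemma}
\label{lem:family}
One can choose $(q,x,y)$ with $|f_x(e_y)|\ge\tau$, a number $F_0>0$, and a sequence $\delta_n\to0$, such that for infinitely many $n$ there is a set $\cT_n\subseteq\cW_n(\delta_n)$ with the following properties. It has at least $e^{hn-O(1)}$ elements, and each of them has at least $F_0n$ empty sites of level $\eta$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:typical} there is a sequence $\delta_n\to0$ with $\#\cW_n(\delta_n)\ge c_0e^{hn}$ for large $n$. A word $w\in\cW_n(\delta_n)$ has $\log\|\pi(w)\|=n\chi(v)+o(n)$, and $R|w|\le(1+\varepsilon)n+o(n)$ by \eqref{eq:N}. In view of \eqref{eq:v}, Lemma \ref{lem:pliss} applies to $w$ for large $n$. There are finitely many triples $(q,x,y)$. We apply the pigeonhole principle first to the factorizations of one word, then to the words, and then to the values of $n$.
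\end{proof}

We keep $(q,x,y)$, $F_0$ and $\cT_n$ fixed, and $n$ will run through the infinite set of the lemma. Let $\cC$ and $\cD$ be the sets of non-zero vectors whose direction is within $\tau/8$ and within $\tau/4$ of $e_y$, respectively.

\begin{definition}
A word $w$ is \emph{aligned} if $\pi(w)\cD\subseteq\cC$. We denote by $\cU$ the set of aligned loops at $q$.
\end{definition}

Since $\cC\subseteq\cD$, the set $\cU$ is closed under concatenation. For brevity, a \emph{left end} is a $2\eta$-backward word that ends with $x$, and a \emph{right end} is a $2\eta$-forward word that begins with $y$.

\begin{lemma}
\label{lem:additive}
A word that is both a left end and a right end is aligned. Moreover, there is a constant $C_0$ such that
\[
\Big\|\kappa(b_0b_1\cdots b_k)-\sum_{j=0}^k\kappa(b_j)\Big\|\le C_0k
\]
whenever $b_0$ is a left end, $b_1,\dots,b_{k-1}$ are aligned, and $b_k$ is a right end.
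\end{lemma}

\begin{proof}
By Lemma \ref{lem:converge} and the choice of $m$, a left end $b$ satisfies $|f_b(z)|\ge\tau/2$ for all unit vectors $z\in\cD$. For a right end $b$, the vector $e_b$ is within $\tau^2/100$ of $e_y$. If $b$ is both, then \eqref{eq:svd} shows that the direction of $\pi(b)z$ is within $\tau/50$ of $e_b$. This proves the first claim.

Next let $b$ be any aligned word. We claim that
\begin{equation}
\label{eq:cone}
\|\pi(b)z\|\ge\frac{r^2}{6}\,\|\pi(b)\|\quad\text{for all unit vectors }z\in\cC,
\end{equation}
where $r\in(0,1)$ is such that the closed $r$-balls around the unit vectors of $\cC$ lie in $\cD$. The linear form $l:=\langle e_y,\pi(b)\,\cdot\,\rangle$ has no zero on $\cD$, and so $\|\pi(b)z\|\ge|l(z)|\ge r\|l\|$. On the other hand, $\|\pi(b)z'\|\le2|l(z')|$ for $z'\in\cD$. Applying this on the $r$-ball around $e_y$ gives $r\|\pi(b)\|\le6\|l\|$, and \eqref{eq:cone} follows.

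Now take a unit vector that $\pi(b_k)$ maps to $\|\pi(b_k)\|e_{b_k}\in\cC$, and apply $\pi(b_{k-1}),\dots,\pi(b_0)$ in turn. The vector stays in $\cC$ until the last step. By \eqref{eq:cone}, and by $|f_{b_0}|\ge\tau/2$ in the last step,
\[
\log\|\pi(b_0\cdots b_k)\|\ge\sum_j\log\|\pi(b_j)\|-O(k).
\]
The estimate \eqref{eq:defect} in the appendix turns this into the second claim.
\end{proof}

\subsection{Insertion and Deletion}

For $u\in\cU$ we introduce the two numbers
\[
J(u):=2\rho(\kappa(u))\qquad\text{and}\qquad\varphi(u):=|u|-\psi(\kappa(u)).
\]
Inserting $u$ at an empty site, or deleting it at a $u$-site, takes a word of $L$ to a word of $L$. In particular, the new word is geodesic.

\begin{lemma}
\label{lem:modify}
There is a constant $C_2$, independent of $u\in\cU$, such that the following holds for all sufficiently small $\delta>0$ (depending on $u$), all large $n$, and $k:=\lfloor\delta n\rfloor$.
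\begin{enumerate}[(i)]
\item Consider the words obtained from words in $\cW_n(\delta)$ by inserting $u$ at $k$ empty sites of level $2\eta$ whose positions are at least $m$ apart. Their number is at most
\[
\exp\big(hn+\delta n\,(J(u)-c\,\varphi(u)_++C_2)\big).
\]
\item Consider the words obtained from words in $\cW_n(\delta)$ by deleting $u$ at $k$ $u$-sites of level $2\eta$ whose positions are at least $m+|u|$ apart. Their number is at most
\[
\exp\big(hn+\delta n\,(-J(u)-c\,\varphi(u)_-+C_2)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the shorter word is $b_0b_1\cdots b_k$ and the longer one is $b_0ub_1u\cdots ub_k$. Here $b_0$ is a left end and $b_k$ is a right end. Each other $b_j$ is a prefix of a right end and a suffix of a left end, and has at least $m$ letters. So it is both a right end and a left end, and hence aligned. Lemma \ref{lem:additive} applies to both products and gives
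\begin{equation}
\label{eq:shift}
\|\kappa(b_0ub_1\cdots ub_k)-\kappa(b_0b_1\cdots b_k)-k\,\kappa(u)\|\le3C_0k .
\end{equation}
For large $n$ the new words therefore lie in $\cW_n(\pm\delta\kappa(u),\pm\delta|u|;(3C_0+2)\delta)$, with the upper signs in case (i). We apply Corollary \ref{cor:count}. For fixed $u$ its last term is $o(\delta)$, so that we can take $C_2:=C_1(3C_0+2)+2$.
\end{proof}

We also have to recognize the inserted loops in the new word.

\begin{lemma}
\label{lem:stable}
For every $u\in\cU$ there is an $M\ge m$ with the following property. If $u$ is inserted into $w\in L$ at empty sites of level $\eta$ whose positions are at least $M$ apart, then every inserted copy is a $u$-site of level $2\eta$ in the new word.
\end{lemma}

\begin{proof}
Let the new word be $b_0ub_1\cdots ub_k$. The states and the adjacent words $x$ and $y$ are as required. We show that $b_0ub_1\cdots ub_i$ is $2\eta$-backward for $i<k$; the forward condition is proved in the same way.

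Each $b_j$ with $j<k$ is $\eta$-backward, so that it suffices to consider a suffix $p$ that is longer than $b_i$. Let $l\ge1$ be the number of the pieces $b_1,\dots,b_i$ that it contains completely. Then $|p|\ge lM$. After removing at most $m+|u|$ letters from the beginning of $p$, we obtain either $b_i$ or a product as in Lemma \ref{lem:additive}. Its factors are $\eta$-backward words and at most $l$ copies of $u$. Removing a letter changes $\log\|\pi(p)\|$ by at most $R$, and $\log\|\pi(u)\|\ge0$. Hence
\[
\log\|\pi(p)\|\ge(1-\eta)R|p|-C_ul
\]
for a constant $C_u$ that depends only on $u$. It suffices to choose $M\ge C_u/(\eta R)$.
\end{proof}

\section{Rigidity of Loops}
\label{sec:main}

In this section we determine the lengths of the loops in $\cU$, and derive the contradiction that proves the main theorem.

\subsection{Lengths of Aligned Loops}

We put $\Lambda:=\nu+2$, so that for $\delta<1$ and large $n$ a word in $\cW_n(\delta)$ has at most $\Lambda n$ positions. We shall use the following elementary count. Among at least $Fn$ positions one can choose $k$ that are pairwise at least $M$ apart in at least
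\begin{equation}
\label{eq:choose}
(Fn/2)^k/k!
\end{equation}
ways, provided that $4Mk\le Fn$. For $u\in\cU$ we define
\[
F(u):=2\Lambda\exp\big(C_2+2-J(u)-c\,\varphi(u)_-\big).
\]

\begin{lemma}
\label{lem:few}
Let $u\in\cU$. For all sufficiently small $\delta>0$ and all large $n$, at most $e^{(h-\delta)n}$ words in $\cW_n(\delta)$ have $F(u)n$ or more $u$-sites of level $2\eta$.
\end{lemma}

\begin{proof}
Let $Z$ be the number of these words, and let $k:=\lfloor\delta n\rfloor$. By \eqref{eq:choose} there are at least $Z(F(u)n/2)^k/k!$ ways to choose such a word together with $k$ sites as in Lemma \ref{lem:modify}\,(ii). The choice is determined by the shortened word and $k$ distinct positions in it. So each shortened word arises at most $(\Lambda n)^k/k!$ times, and
\[
Z\Big(\frac{F(u)}{2\Lambda}\Big)^k\le\exp\big(hn+\delta n(-J(u)-c\,\varphi(u)_-+C_2)\big).
\]
By the definition of $F(u)$ this gives $Z\le e^{(h-2\delta)n+O(1)}$.
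\end{proof}

\begin{proposition}
\label{prop:length}
Every $u\in\cU$ satisfies $|u|=\psi(\lambda(u))$.
\end{proposition}

\begin{proof}
Fix $u$, a number $\delta$ as in Lemma \ref{lem:few}, and $M$ as in Lemma \ref{lem:stable}. Let $\delta'>0$ be much smaller than $\delta$, and let $k:=\lfloor\delta'n\rfloor$. We consider the pairs that consist of a word in $\cT_n$ and $k$ empty sites of level $\eta$ in it, with positions at least $M$ apart. By Lemma \ref{lem:family} and \eqref{eq:choose}, their number $P$ satisfies
\[
P\ge e^{hn-O(1)}(F_0n/2)^k/k! .
\]
To each pair we assign the word $w^*$ obtained by inserting $u$ at the chosen sites. By \eqref{eq:shift} it lies in $\cW_n(\delta)$, if $\delta'$ is small enough. By Lemma \ref{lem:stable} the pair is determined by $w^*$ and $k$ of its $u$-sites of level $2\eta$.

According to Lemma \ref{lem:few}, the words $w^*$ with at least $F(u)n$ such sites account for at most $e^{(h-\delta)n}(\Lambda n)^k/k!$ pairs. If $\delta'\log(2\Lambda/F_0)<\delta/2$ and $n$ is large, this is less than $P/2$. Every other $w^*$ accounts for at most $(F(u)n)^k/k!$ pairs. Hence there are at least
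\[
e^{hn-O(1)}\Big(\frac{F_0}{2F(u)}\Big)^k
\]
different words $w^*$. Since $\cT_n\subseteq\cW_n(\delta')$ for large $n$, we can compare this with Lemma \ref{lem:modify}\,(i) for $\delta'$. Letting $n\to\infty$ we obtain
\[
\log\frac{F_0}{2F(u)}\le J(u)-c\,\varphi(u)_++C_2 .
\]
When we insert the definition of $F(u)$, the two terms $J(u)$ cancel, and we are left with
\[
c\,|\varphi(u)|\le2C_2+2+\log(4\Lambda/F_0).
\]
The right hand side does not depend on $u$. We apply the inequality to the powers $u^j\in\cU$, divide by $j$, and use $\kappa(u^j)/j\to\lambda(u)$.
\end{proof}

It remains to see that there are enough aligned loops.

\begin{proposition}
\label{prop:dense}
The elements represented by $\cU$ form a Zariski dense subsemigroup of $G$.
\end{proposition}

The proof consists of a lower and an upper bound for one series. Let $\cU_0\subseteq\cU$ be the set of those loops at $q$ that are both left ends and right ends.

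\begin{lemma}
\label{lem:diverge}
We have $\sum_{u\in\cU_0}e^{-J(u)}=\infty$.
\end{lemma}

\begin{proof}
Fix a large integer $I$. We divide the positions of a word $w\in\cT_n$ into at most $2\Lambda n/I$ intervals of length at most $I$. By the Cauchy--Schwarz inequality there are at least
\[
\Big(\frac{F_0^2I}{4\Lambda}-(m+1)\Lambda\Big)n
\]
pairs of empty sites of level $\eta$ whose distance is between $m$ and $I$. The subword $u$ between the two sites of such a pair lies in $\cU_0$, and forms a $u$-site of level $2\eta$. Different pairs give different factorizations of $w$.

Only finitely many $u\in\cU_0$ have $|u|\le I$. For large $n$, Lemma \ref{lem:few} therefore provides a word $w\in\cT_n$ that has fewer than $F(u)n$ $u$-sites for each of them. Thus
\[
\sum_{u\in\cU_0}F(u)\ge\frac{F_0^2I}{4\Lambda}-(m+1)\Lambda .
\]
Finally, $I$ is arbitrary and $F(u)\le2\Lambda e^{C_2+2}e^{-J(u)}$.
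\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Different loops at $q$ represent different elements. Otherwise they would have the same length, because the words of $L$ are geodesic. Products of $j$ of them would then yield $2^j$ words of $L$ for a single element of length $O(j)$, contradicting admissibility.

Let $H$ be the Zariski closure of the semigroup represented by $\cU$. It is a group, and it is reductive by Appendix \ref{app:groups}. Suppose that its Lie algebra $\mathfrak h$ is not all of $\mathfrak g$. By Mostow's theorem \cite{Mos} we may assume, after a conjugation, that $H$ is stable under the Cartan involution and has a Cartan subspace $\fa_H\subseteq\fa$. The conjugation changes $\kappa$ by a bounded amount.

For $\xi\in\fa_H$ let $2\rho_H(\xi)$ be the sum of the positive eigenvalues of $\mathrm{ad}\,\xi$ on $\mathfrak h$. By discreteness and the formula for the Haar measure of $H$, only $O(e^{2\rho_H(\xi)})$ lattice elements have their Cartan projection with respect to $H$ within distance one of $\xi$. Suppose one of them is represented by $u\in\cU_0$. By \eqref{eq:regular}, every root then has absolute value at least $\theta\|\xi\|-O(1)$ at $\xi$. The root spaces generate $\mathfrak g$, so $\mathfrak h$ does not contain all of them. Since it is stable under the Cartan involution, it misses a part of the positive eigenspaces of $\mathrm{ad}\,\xi$, if $\xi$ is large. Therefore
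\[
2\rho_H(\xi)\le J(u)-\theta\|\xi\|+O(1).
\]
Summing over a net of points $\xi$ in $\fa_H$ we get $\sum_{u\in\cU_0}e^{-J(u)}<\infty$, in contradiction to Lemma \ref{lem:diverge}.
\end{proof}

\subsection{The Main Theorem}

We now combine the two propositions.

\begin{theorem}
\label{th:main}
Let $G$ be a connected semisimple Lie group with trivial centre, without compact factors, and of real rank at least two. Let $\Gamma\subseteq G$ be an irreducible uniform lattice, and let $S$ be a round generating set. Then no admissible set of geodesic words over $S$ is regular. In particular, $\Gamma$ has no regular geodesic normal form over $S$.
\end{theorem}

\begin{proof}
Suppose that $L$ is admissible and regular. By Proposition \ref{prop:dense} and Theorem \ref{th:benoist}, the vectors $\lambda(u)$ with $u\in\cU$ generate a dense subgroup of $\fa$. By Proposition \ref{prop:length} the linear form $\psi$ takes integer values on this subgroup. Hence $\psi=0$. But $\psi(v)=\nu>0$.
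\end{proof}

\begin{corollary}
For $\Gamma$ as in Theorem \ref{th:main} and all sufficiently large $T$, the following statements hold over the generating set $S_T$.
\begin{enumerate}[(i)]
\item There is no regular geodesic normal form. In particular, the ShortLex normal form is not regular for any ordering of $S_T$.
\item There is no finite complete rewriting system for $\Gamma$ whose rules do not increase length.
\end{enumerate}
\end{corollary}

\begin{proof}
Example \ref{ex:balls} gives (i). The irreducible words of a system as in (ii) are those that avoid finitely many subwords, so they form a regular language. It contains one word for each element. That word is geodesic, since it is obtained by rewriting a geodesic word.
\end{proof}

Uniform lattices of rank one are hyperbolic, and hence strongly Markov \cite[Th\'eor\`eme 13]{GH}. So we obtain a dichotomy.

\begin{corollary}
An irreducible uniform lattice in a non-trivial connected semisimple Lie group with trivial centre and without compact factors is strongly Markov if and only if the real rank is one.
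\end{corollary}

\begin{remark}
Roundness was needed only to produce the sites of Lemma \ref{lem:family}. For an arbitrary generating set we cannot rule out that typical geodesics leave their flats and retrace long stretches in some root direction. Inserting a loop into such a stretch destroys the cancellation, and \eqref{eq:shift} fails. The bound on the number of representatives was needed to pass between words and elements. For the language of all geodesics over a round generating set, Theorem \ref{th:main} shows only that it is either not regular or not of subexponential ambiguity.
\end{remark}

\appendix

\section{Background on Semisimple Groups}

We collect the notation and the published results used above.

\subsection{Cartan and Jordan Projections}
\label{app:groups}

For the following facts see \cite[Chapter 6]{BQ}. Let $\mathfrak g$ be the Lie algebra of $G$. We fix a maximal compact subgroup $K$, a Cartan subspace $\fa$, and a closed Weyl chamber $\fa^+$. The sum of the positive roots, counted with multiplicity, is denoted by $2\rho$. The \emph{Cartan projection} $\kappa\colon G\to\fa^+$ is defined by $g\in K\exp(\kappa(g))K$. It satisfies
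\[
\|\kappa(g_1gg_2)-\kappa(g)\|\le\|\kappa(g_1)\|+\|\kappa(g_2)\| .
\]
The \emph{Jordan projection} is $\lambda(g):=\lim_j\kappa(g^j)/j$. The Haar measure has the density $\prod_{\alpha>0}(\sinh\alpha)^{\dim\mathfrak g_\alpha}$ in Cartan coordinates. So the set of all $g$ with $\|\kappa(g)-\xi\|\le1$ has volume comparable to $e^{2\rho(\xi)}$, for $\xi\in\fa^+$.

For each simple root $\alpha_i$ there is a representation $\pi_i$ on a Euclidean space, whose highest weight $\chi_i$ is a positive multiple of the corresponding fundamental weight. It can be chosen such that $\log\|\pi_i(g)\|=\chi_i(\kappa(g))$, and such that the ratio of the two largest singular values of $\pi_i(g)$ is $e^{\alpha_i(\kappa(g))}$. We put
\[
\pi:=\bigotimes_i\pi_i\qquad\text{and}\qquad\chi:=\sum_i\chi_i .
\]
Then $\log\|\pi(g)\|=\chi(\kappa(g))$, and the ratio of the two largest singular values of $\pi(g)$ is $\min_ie^{\alpha_i(\kappa(g))}$. The functions $\chi_i\circ\kappa$ are subadditive, and the $\chi_i$ form a basis of $\fa^*$. Hence there is a constant $C$ with
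\begin{equation}
\label{eq:defect}
\Big\|\sum_j\kappa(g_j)-\kappa(g_0\cdots g_k)\Big\|\le C\Big(\sum_j\log\|\pi(g_j)\|-\log\|\pi(g_0\cdots g_k)\|\Big).
\end{equation}

\begin{theorem}[Benoist \cite{Ben}; see also {\cite[Chapter 7]{BQ}}]
\label{th:benoist}
The Jordan projections of the elements of a Zariski dense subsemigroup of $G$ generate a dense subgroup of $\fa$.
\end{theorem}

By the arithmeticity theorem of Margulis \cite{Mar}, there are a $\Q$-almost simple group $\mathbb G$ and an epimorphism $\mathbb G(\R)^0\to G$ with compact kernel, under which the group of integer points becomes commensurable with $\Gamma$. As $\Gamma$ is uniform, $\mathbb G$ is anisotropic over $\Q$, and all its $\Q$-subgroups are reductive. Consequently, every subgroup of $\Gamma$ has reductive Zariski closure in $G$.

\subsection{Entropy and Measure Rigidity}
\label{app:entropy}

We write $h_\mu(a)$ for the entropy of a smooth diffeomorphism $a$ of a compact manifold with respect to an invariant probability measure $\mu$. We use four facts.
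\begin{enumerate}
\item[(E1)] Let $E_n$ be $(n,r)$-separated sets with $\frac1n\log\#E_n\to H$. Every weak limit $\mu$ of the uniform measures on their orbit segments of length $n$ is invariant, and has $h_\mu(a)\ge H$ \cite[proof of Theorem 8.6]{Wal}.
\item[(E2)] Entropy commutes with integrals of invariant measures \cite[Theorem 8.4]{Wal}.
\item[(E3)] Entropy is an upper semicontinuous function of the measure \cite{New}.
\item[(E4)] Entropy is at most the integral of the sum of the positive Lyapunov exponents \cite{Rue}.
\end{enumerate}

The following is the real case of \cite[Theorem 1.1]{EL}, in the form in which we need it.

\begin{theorem}[Einsiedler--Lindenstrauss]
\label{th:EL}
Let $\mathbb G$ be a $\Q$-almost simple group of real rank at least two, and let $\Gamma'\subseteq\mathbb G(\R)$ be an arithmetic lattice. Let $\mu$ be a probability measure on $\Gamma'\backslash\mathbb G(\R)$ that is invariant and ergodic under the group $A'$ of real points of a maximal $\R$-split torus. Then $\mu$ is supported on a periodic orbit $\Gamma'\mathbb L(\R)g$ of a reductive $\Q$-subgroup $\mathbb L$. This subgroup is an almost direct product of a torus and semisimple $\Q$-groups $\mathbb L_I$, $\mathbb L_R$ and $\mathbb L_Z$ such that
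\begin{enumerate}[(i)]
\item $\mu$ is invariant under a subgroup of finite index in $g^{-1}\mathbb L_I(\R)g$;
\item for every $\Q$-almost simple factor $\mathbb M$ of $\mathbb L_R$, the group $A'\cap g^{-1}\mathbb M(\R)g$ has rank one;
\item the elements of $A'\cap g^{-1}\mathbb L_Z(\R)g$ have entropy zero.
\end{enumerate}
\end{theorem}

It implies an entropy gap. For split simple groups such a gap goes back to Einsiedler and Katok \cite{EK}.

\begin{corollary}
\label{cor:gap}
Let $v$ lie in the interior of $\fa^+$, let $a:=\exp v$, and let $\mu$ be an $A$-invariant, ergodic probability measure on $Y=\Gamma\backslash G$. Then $h_\mu(a)\le2\rho(v)$, and if $\mu\neq\mu_Y$, then
\[
h_\mu(a)\le2\rho(v)-\min_{\alpha>0}\alpha(v).
\]
\end{corollary}

\begin{proof}
The first bound is (E4). For the second we lift $\mu$ to an $A$-ergodic measure on an arithmetic quotient of $\mathbb G(\R)$, and average over the finite group $A'/A$. Neither step lowers the entropy. Now we apply Theorem \ref{th:EL}.

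Suppose first that $\mathbb L=\mathbb G$. This group is $\Q$-almost simple of real rank at least two, so it is $\mathbb L_I$ or $\mathbb L_Z$. In the first case $\mu$ is absolutely continuous, hence equal to $\mu_Y$ by Moore's theorem. In the second case the entropy vanishes.

Now suppose that $\mathbb L\ne\mathbb G$. The Lie algebra $\mathfrak l$ of $g^{-1}\mathbb L(\R)g$ contains $\fa$, because $A$ preserves the support of the measure. It does not contain all root spaces. Otherwise the largest ideal of $\mathrm{Lie}\,\mathbb G$ inside $\mathrm{Lie}\,\mathbb L$, which is defined over $\Q$, would be non-zero and proper. So $\mathfrak l$ misses a part of a positive or of a negative root space. We apply (E4) on the periodic orbit, to whichever of $a$ and $a^{-1}$ expands that root space, and use $h_\mu(a)=h_\mu(a^{-1})$.
\end{proof}

\end{document}
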